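\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsthm}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{problem}{Problem}
\theoremstyle{definition}
\newtheorem{example}{Example}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\W}{\Omega}
\newcommand{\z}{\zeta}
\newcommand{\p}{\partial}
\newcommand{\dbar}{\overline\partial}
\newcommand{\re}{\operatorname{Re}}

\title[Supnorm estimates on smooth convex domains]
{A short proof of supnorm estimates for $\overline\partial$ on smooth convex domains in $\mathbb C^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that Henkin's solution of the $\dbar$ equation satisfies supnorm
estimates on every bounded convex domain in $\C^2$ with $C^3$ boundary. This
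gives a short proof of the theorem of Forn\ae ss, Lee and Zhang on domains of
infinite exponential type, and removes the restriction that the exponent be
less than $1$.
\end{abstract}

\maketitle

\section{Introduction}

Let $f$ be a bounded $\dbar$-closed $(0,1)$-form on a smoothly bounded
pseudoconvex domain $\W\subset\C^n$. The equation $\dbar u=f$ has a bounded
solution if $\W$ is strongly pseudoconvex \cite{GL,He1,Ke} or convex of finite
type \cite{DFF}, but it need not have one in general, even in $\C^2$
\cite{Be}. On smooth convex domains of arbitrary type in $\C^2$, Polking
\cite{Po} proved $L^p$ estimates for $1<p<\infty$, and Range \cite{Ra2} showed
that bounded data have solutions in BMO. Forn\ae ss, Lee and Zhang \cite{FLZ}
obtained supnorm estimates on several convex domains of infinite exponential
type with exponent $\alpha<1$, and left open whether this bound is optimal.
Khanh \cite{Kh} extended their argument to more general flat profiles, under an
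integrability condition which for exponentials again means $\alpha<1$. In this
paper we give one short argument that covers all smooth convex domains in
$\C^2$, and hence all exponents.

\subsection{Convex domains of arbitrary type in $\C^2$}

The following question is posed in \cite{FLZ}. For domains with $C^1$ boundary
it appears in \cite[Problem 3]{FK}; see also the introduction of \cite{Du}.

\begin{problem}
Given a bounded convex domain $\W\subset\C^2$, is there a constant $C$ such
that every $\dbar$-closed $(0,1)$-form $f$ with bounded measurable coefficients
equals $\dbar u$ for some $u$ with $\|u\|_\infty\le C\|f\|_\infty$?
\end{problem}

We prove in Theorem \ref{main} that the answer is yes whenever $\p\W$ is of
class $C^3$, and that for $f\in C^1(\overline\W)$ the estimate holds for
Henkin's integral solution itself. The cases treated in \cite{FLZ}, for
$\alpha<1$, are the following.

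\begin{example}\label{ex}
Let $\alpha>0$. Two domains with totally real flat parts are
\begin{align*}
\W_1&=\{\re z_2+\exp(-1/|z_1|^\alpha)+M\psi(|z|^2)<0\},\\
\W_2&=\{\re z_2+\exp(-1/|\re z_1|^\alpha)+M\psi(|z|^2)<0\}.
\end{align*}
Here $\psi$ is smooth and convex, zero on $[0,\epsilon^2]$ and strictly
increasing afterwards, $\epsilon$ is small, and $M$ is large. Two domains with
Levi flat faces are the rounded truncated ball and the rounded bidisc,
\[
\W_3=\{\chi(|z_1|^2)+|z_2|^2<4\},\qquad
\W_4=\{\tilde\chi(|z_1|)+\tilde\chi(|z_2|)<2-a\}.
\]
The function $\chi$ is smooth and convex, equals $1$ on $[0,1]$, equals
$1+\exp(-(t-1)^{-\alpha/2})$ just to the right of $1$, and has slope $1$ for
large $t$. The function $\tilde\chi$ equals $1-a$ on $[0,1-a]$ and
$1-a+b\exp(-(t^2-(1-a)^2)^{-\alpha/2})$ afterwards, where $a>0$ is so small
that $\tilde\chi$ is convex on $[0,1]$ and $b$ is fixed by $\tilde\chi(1)=1$.
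\end{example}

The proofs in \cite{FLZ,Kh} integrate the absolute value of the Henkin kernel
over the curved part of the boundary. This requires a lower bound for the
support function $F$ adapted to each defining function, followed by estimates
of logarithmic integrals, and it is there that the condition $\alpha<1$ arises.
A condition of the same kind already occurs in Verdera's work \cite{Ve} on
Henkin operators acting on arbitrary bounded boundary data. The Levi flat faces
in \cite{FLZ} need a further argument, Henkin's integration by parts on the
bidisc \cite{He2}.

We do not divide the boundary into flat and curved pieces, and we use no
information about its flatness. We cut off the kernel near the zeros of $F$ and
apply Stokes' theorem once. Two volume integrals remain, and both are estimated
by taking $F$ as a coordinate. Turning a boundary integral into a volume
integral is a standard device \cite{BA,Po,Ra1,Ra2}, and the use of the support
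function as a coordinate goes back to \cite{He1}. What appears to be new is the
scale \eqref{delta} of the cutoff, together with the estimate along the level
surfaces of $F$ in Lemma \ref{level}.

Section 2 recalls Henkin's formula, which is the only result from several
complex variables that we quote, and proves two elementary inequalities.
Section 3 contains the proof of the theorem. In Section 4 we return to
Example \ref{ex}.

\section{Background Results}

\subsection{Henkin's formula on a convex domain}

Let $\W\subset\C^2$ be a bounded convex domain with $C^3$ boundary. We may
assume $0\in\W$. If $\mu$ is the Minkowski functional of $\W$, then
$\rho=\mu^4-1$ is a convex defining function of class $C^3$ on all of $\C^2$.
The symbol $\lesssim$ hides constants that are independent of the point
$z\in\W$ and of the form $f$.

For $X,Y\in\C^2$ write $X\cdot Y=X_1Y_1+X_2Y_2$ and $[X,Y]=X_1Y_2-X_2Y_1$. Put
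\[
s=s(\z)=\Big(\frac{\p\rho}{\p\z_1},\frac{\p\rho}{\p\z_2}\Big),\qquad
v=\z-z,\qquad F=s\cdot v,\qquad h=\frac{[s,\bar v]}{F\,|v|^2},
\]
and $\omega=d\z_1\wedge d\z_2$. These quantities are always differentiated with
respect to $\z$. For $\z\in\p\W$ the kernel $h$ does not depend on the choice
of defining function.

\begin{prop}[{\cite{He1}; see \cite[Chapter IV]{Ra1}}]\label{henkin}
There are absolute constants $c_1,c_2$ with the following property. If
$f=f_1d\bar\z_1+f_2d\bar\z_2$ is $\dbar$-closed and of class $C^1$ on
$\overline\W$, and
\[
Hf(z)=c_1\int_{\p\W}h\,f\wedge\omega,\qquad
Kf(z)=c_2\int_\W\frac{f_1\bar v_1+f_2\bar v_2}{|v|^4}\,dV(\z),
\]
then $u=Hf+Kf$ solves $\dbar u=f$ on $\W$.
\end{prop}

We also need the usual identity, valid where $F\ne0$,
\begin{equation}\label{dh}
\dbar h=\frac{[\bar v,d\bar v]}{|v|^4}-\frac{[s,\dbar s]}{F^2}.
\end{equation}
To check it, write $h=[A,B]$ with $A=s/F$ and $B=\bar v/|v|^2$, and let
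$D=\p/\p\bar\z_j$. Since $A\cdot v=B\cdot v=1$, the vectors $DA$, $DB$ and
$A-B$ all annihilate $v$, so they are parallel. Hence
$Dh=[DA,B]+[A,DB]=[B,DB]-[A,DA]$, which is \eqref{dh}.

\subsection{Two elementary inequalities}

The first is the classical gradient bound for a nonnegative function \cite{Gl},
applied to $\rho$ minus its tangent plane.

\begin{lem}\label{support}
There is $c>0$ such that the function
\begin{equation}\label{delta}
\delta(\z,z)=c\,\big(|s(\z)-s(z)|^2+|\rho(z)|\big)
\end{equation}
satisfies $|F|\ge2\delta$ for all $\z\in\p\W$ and $z\in\W$.
\end{lem}

\begin{proof}
By convexity, $g(w)=\rho(w)-2\re\big(s(\z)\cdot(w-\z)\big)\ge0$ on $\C^2$. We
have $g(z)=2\re F-|\rho(z)|$ and $|\nabla g(z)|=2|s(\z)-s(z)|$. Let $L$,
independent of $\z$ and $z$, bound both $|\nabla g(z)|$ and the Hessian of
$\rho$ within distance $1$ of $\W$. Taylor's formula gives
\[
0\le g\big(z-\nabla g(z)/L\big)\le g(z)-|\nabla g(z)|^2/(2L).
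\]
Thus $2\re F\ge|\rho(z)|+(2/L)|s(\z)-s(z)|^2$.
\end{proof}

\begin{lem}\label{calc}
Let $p$ be a real $C^2$ function on a bounded interval $J$, with
$|p'|,|p''|\le m$. Then for every $\sigma>0$,
\[
\int_{\{|p|\le\sigma\}}|p'|\,dt\le C\sqrt\sigma,
\]
where $C$ depends only on $m$ and the length $|J|$.
\end{lem}

\begin{proof}
Integration by parts gives
\[
\int_{\{|p|\le\sigma\}}(p')^2\le2\int_J\frac{\sigma^2(p')^2}{\sigma^2+p^2}
=2\sigma\int_Jp'\,\Big(\arctan\frac p\sigma\Big)'\le\pi m(2+|J|)\,\sigma .
\]
Now apply the Cauchy--Schwarz inequality.
\end{proof}

\section{Cutting off the Henkin kernel}

We first look at the level sets of $F(\cdot,z)$. For $X\in\C^2=\R^4$ let $\p_X$
be the real directional derivative. The form $Q(X,Y)=\re(\p_Xs\cdot Y)$ is half
the real Hessian of $\rho$, so it is symmetric and positive semidefinite. Also
\begin{equation}\label{dF}
\p_XF=s\cdot X+\p_Xs\cdot v.
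\end{equation}

\begin{lem}\label{level}
\textup{(a)} At a point where $F=0$ and $s\ne0$, the differential
$dF:\R^4\to\C$ is onto.

\textup{(b)} At a point where $dF$ is onto, let $T$ be its kernel and
$\kappa=\max\{|\p_Xs|:X\in T,\ |X|=1\}$. Then $|[s,\dbar s]|\lesssim\kappa$,
uniformly as long as $\z$, $z$ and $1/|s|$ stay bounded.
\end{lem}

\begin{proof}
(a) Otherwise there is $\lambda\in\C\setminus\{0\}$ with
$\re(\lambda\,dF)=0$. By \eqref{dF} this means
\[
\re(\lambda s\cdot X)+Q(X,\lambda v)=0\qquad\text{for all }X.
\]
Taking $X=\lambda v$ gives $Q(\lambda v,\lambda v)=-\re(\lambda^2F)=0$. Since
$Q$ is semidefinite, $Q(\cdot,\lambda v)=0$. Then $s=0$, a contradiction.

(b) Let $P$ be the orthogonal projection onto the real $2$-plane
$E=\{Y:s\cdot Y=0\}$. For $X\in T$, \eqref{dF} gives
\[
|X-PX|=|s\cdot X|/|s|\le C\kappa|X|.
\]
We may assume $C\kappa\le1/2$, since $[s,\dbar s]$ is bounded. Then $P$ maps
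the $2$-plane $T$ bijectively onto $E$, and each $Y\in E$ equals $PX$ for some
$X\in T$ with $|X|\le2|Y|$. Hence
\[
|\p_Ys|\le|\p_Xs|+|\p_{X-PX}s|\lesssim\kappa|Y|\qquad(Y\in E).
\]
The vectors $\ell=(-s_2,s_1)$ and $i\ell$ lie in $E$. By the symmetry of $Q$,
for every $X\in\R^4$,
\[
[s,\p_Xs]=\p_Xs\cdot\ell=Q(\ell,X)-iQ(i\ell,X).
\]
Therefore $|[s,ds]|\lesssim|\p_\ell s|+|\p_{i\ell}s|\lesssim\kappa$, and
$[s,\dbar s]$ is the $(0,1)$ part of $[s,ds]$.
\end{proof}

\begin{thm}\label{main}
Let $\W\subset\C^2$ be a bounded convex domain with $C^3$ boundary. There is a
constant $C$ such that, for every $\dbar$-closed $(0,1)$-form $f$ of class
$C^1$ on $\overline\W$, Henkin's solution $u=Hf+Kf$ of $\dbar u=f$ satisfies
\[
\|u\|_\infty\le C\|f\|_\infty .
\]
If $f$ is only bounded, measurable and $\dbar$-closed in the sense of
distributions, then $\dbar u=f$ still has a solution with this bound.
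\end{thm}

\begin{proof}
Let $f$ be of class $C^1$ on $\overline\W$. Since $|v|^{-3}$ is locally
integrable in $\R^4$, we have $\|Kf\|_\infty\lesssim\|f\|_\infty$. It remains
to bound $Hf(z)$ for $z\in\W$.

\emph{Stokes' theorem.} Fix a smooth function $\eta$ with $\eta=0$ on $[0,1]$
and $\eta=1$ on $[2,\infty)$, and put
\[
k=\eta(|F|/\delta)\,h.
\]
Because $\delta\ge c|\rho(z)|>0$, the function $k$ vanishes near $\{F=0\}$,
and in particular near $\z=z$. So $k\in C^1(\overline\W)$. By Lemma
\ref{support}, $k=h$ on $\p\W$. Since $\dbar f=0$,
\[
Hf(z)=c_1\int_\W\dbar k\wedge f\wedge\omega .
\]
The gradient of $\eta(|F|/\delta)$ is supported where $\delta\le|F|\le2\delta$,
and there it is $O(1/|F|)$. Also $|h|\lesssim1/(|F||v|)$. Together with
\eqref{dh} this gives $|Hf(z)|\lesssim(1+I+II)\|f\|_\infty$, where
\[
I=\int_{\W\cap\{\delta\le|F|\le2\delta\}}\frac{dV}{|F|^2|v|},\qquad
II=\int_{\W\cap\{\delta\le|F|\}}\frac{|[s,\dbar s]|}{|F|^2}\,dV .
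\]

\emph{Coordinates.} By compactness, it is enough to find a neighborhood $N$ of
each $(\z_0,z_0)\in\overline\W\times\overline\W$ such that the contributions of
$\{\z:(\z,z)\in N\}$ to $I$ and $II$ are bounded uniformly in $z\in\W$. If $F$
or $\delta$ is nonzero at $(\z_0,z_0)$, this is clear, because $|F|$ is then
bounded below on $N\cap\{\delta\le|F|\}$ for small $N$.

Suppose that $F=\delta=0$ at $(\z_0,z_0)$. Then $z_0\in\p\W$ and
$s(\z_0)=s(z_0)\ne0$. By Lemma \ref{level}(a) we can choose two of the four
real coordinates of $\z-\z_0$, say $\xi=(\xi_1,\xi_2)$, so that $\xi$,
$\tau=F$ and $z$ form a $C^2$ coordinate system near $(\z_0,z_0)$. Take
\[
N=\{|\xi_1|<r,\ |\xi_2|<r,\ |\tau|<r,\ |z-z_0|<r\},
\]
with $r$ so small that on $N$ the first two derivatives of $\z$ with respect to
$(\xi,\tau)$ are bounded, $|s|$ is bounded below, and
$|\nabla_\tau\delta|\le1/4$. The last condition can be met because
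$|\nabla_\z\delta|\lesssim|s(\z)-s(z)|$, which vanishes at $(\z_0,z_0)$. On $N$
we have $dV\lesssim d\xi\,dA(\tau)$, where $dA$ is area measure.

\emph{The integral $I$.} Fix $\xi$, and let $\delta_0>0$ be the value of
$\delta$ at $\tau=0$. Then $|\delta-\delta_0|\le|\tau|/4$, so the condition
$\delta\le|\tau|\le2\delta$ confines $\tau$ to the annulus
$\frac45\delta_0\le|\tau|\le4\delta_0$. The integral of $|\tau|^{-2}$ over this
annulus is $2\pi\log5$, whatever $\delta_0$ may be. Moreover
$|v|\ge|\xi-\xi^*|$, where $\xi^*$ consists of the same two coordinates of
$z-\z_0$. Hence the contribution to $I$ is
\[
\lesssim\int_{(-r,r)^2}\frac{d\xi}{|\xi-\xi^*|}\lesssim1 .
\]

\emph{The integral $II$.} The vectors $\p\z/\p\xi_1$ and $\p\z/\p\xi_2$ span
the kernel $T$ of $dF$, and the coefficients of a unit vector in this basis are
at most $1$. So Lemma \ref{level}(b) gives
\[
|[s,\dbar s]|\lesssim\Big|\frac{\p s}{\p\xi_1}\Big|+\Big|\frac{\p s}{\p\xi_2}\Big| .
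\]
Fix $\tau\neq0$, and let $p$ be the real or imaginary part of a component of
$s(\z)-s(z)$. As a function of $\xi$ it has bounded first and second
derivatives, since $\rho\in C^3$. On $\{\delta\le|\tau|\}$ we have
$|p|\le(|\tau|/c)^{1/2}$. Applying Lemma \ref{calc} in the variable $\xi_j$ and
integrating in the other variable, we get
\[
\int_{\{\xi:\,\delta\le|\tau|\}}\Big|\frac{\p s}{\p\xi_j}\Big|\,d\xi
\lesssim|\tau|^{1/4},\qquad j=1,2.
\]
Hence the contribution to $II$ is
\[
\lesssim\int_{|\tau|<r}|\tau|^{-7/4}\,dA(\tau)<\infty .
\]
This proves the first assertion.

Finally, let $f$ be bounded, measurable and $\dbar$-closed. For $0<t<1$ the
form $\sum f_j(t\z)\,d\bar\z_j$ is $\dbar$-closed on a neighborhood of
$\overline\W$. Mollifying these forms and letting $t\to1$, we obtain
$\dbar$-closed forms $f^{(n)}\in C^\infty(\overline\W)$ that converge to $f$ as
distributions and satisfy $\|f^{(n)}\|_\infty\le\|f\|_\infty$. A weak-$*$
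subsequential limit of their Henkin solutions is the required $u$.
\end{proof}

\section{Domains of infinite exponential type}

The results of \cite[Sections 3 and 4]{FLZ} are the case $\alpha<1$ of the
following.

\begin{cor}
For every $\alpha>0$, the conclusions of Theorem \ref{main} hold on each of the
domains $\W_1,\W_2,\W_3,\W_4$ of Example \ref{ex}.
\end{cor}

\begin{proof}
We only have to confirm that these bounded domains are convex and smooth. A
convex nondecreasing function of a nonnegative convex function is convex. So
the defining function of $\W_3$ is convex, and that of $\W_4$ is convex on the
closed unit bidisc, which contains $\W_4$. For $\W_1$ and $\W_2$, the
exponential term has bounded Hessian and is convex on a ball $|z|<\epsilon_0$,
with $\epsilon_0>\epsilon$ because $\epsilon$ is small. The function
$\psi(|z|^2)$ is convex, and outside that ball its Hessian is at least
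$2\psi'(\epsilon_0^2)>0$. So the defining functions are convex for large $M$.
All four are smooth, and they have no critical points on the boundary, since a
critical point of a convex function is a minimum.
\end{proof}

Thus the exponent $1$ is not a threshold for supnorm estimates. Our constant
depends on the smoothness of $\p\W$, and we do not settle the Problem for
convex domains whose boundary is less regular than $C^3$.

\end{document}
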